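\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{step}{Step}
\numberwithin{equation}{section}

\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\cA{\mathcal{A}}
\newcommand\cE{\mathcal{E}}
\newcommand\cK{\mathcal{K}}
\newcommand\cL{\mathcal{L}}
\newcommand\cR{\mathcal{R}}
\newcommand\loc{\mathrm{loc}}
\newcommand\fl{(-\Delta)^s}
\newcommand\re{\operatorname{Re}}
\newcommand\one{\mathbf{1}}

\begin{document}

\title[Unique continuation with drift]{Strong unique continuation for the fractional Laplacian with drift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask whether a solution of $\fl u+b\cdot\nabla u+cu=0$ that vanishes to infinite order at one point must vanish identically. We prove that it must when $s\in(1/2,1)$ and the coefficients are merely bounded, and for every $s\in(0,1)$ when there is no drift. The same holds for solutions that vanish on a set of positive measure. This removes the restriction $s\geq 1/4$ from the known results for bounded potentials, including uniqueness from one measurement in the fractional Calder\'on problem. In the supercritical range $s\in(0,1/2)$, and in dimension at least two, we show that strong unique continuation fails even for real, smooth coefficients. The counterexample is built in coordinates in which the drift is a time derivative.
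\end{abstract}

\subjclass[2020]{Primary 35B60; secondary 35R11, 35S05, 35R30}
\keywords{Fractional Laplacian, drift, strong unique continuation, pseudo-differential operators, Mellin transform}

\maketitle

\tableofcontents

\section{Introduction}
\label{sec:Intro}

Let $s\in(0,1)$ and let $\Omega\subset\RR^n$ be open. This article concerns the equation
\begin{equation}
\label{eq:Equation}
\fl u+b(x)\cdot\nabla u+c(x)u=0\quad\text{in }\Omega,
\end{equation}
where $\fl$ is the Fourier multiplier $|\xi|^{2s}$. By duality, $\fl u$ is a distribution for every $u$ in
$$
L^1_s:=L^1\big(\RR^n,(1+|x|)^{-n-2s}\,dx\big).
$$
On an open set where $u$ vanishes, it is given by
\begin{equation}
\label{eq:Kernel}
\fl u(x)=-c_{n,s}\int_{\RR^n}u(y)|x-y|^{-n-2s}\,dy,\qquad c_{n,s}>0.
\end{equation}

A theorem going back to M.~Riesz \cite{Riesz} states that $u$ and $\fl u$ cannot both vanish on a non-empty open set unless $u\equiv0$. Hence \eqref{eq:Equation} has the weak unique continuation property for all $s$ and all coefficients. The strong property is a different matter. We say that $u$ is \emph{flat} at $x_0$ if
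$$
\int_{B_r(x_0)}|u|^2\,dx=O(r^N)\quad\text{as }r\to0,\quad\forall N>0.
$$
\emph{Strong unique continuation} means that a solution that is flat at a point of $\Omega$ is identically zero. For bounded potentials this is known when $b=0$ and $s\geq1/4$. The range $s<1/4$ was left open in \cite{Ruland,GRSU}, and the results of those articles do not allow a drift. Our first theorem covers both cases.

\begin{thm}[Unique continuation]
\label{thm:Positive}
Let $n\geq1$. Assume either that $d=0$ and $s\in(0,1)$, or that $d=1$ and $s\in(1/2,1)$. Let $u\in L^1_s\cap H^{2s}_{\loc}(\Omega)$ be a complex-valued function such that
\begin{equation}
\label{eq:Inequality}
|\fl u|\leq C_0\big(|u|+d\,|\nabla u|\big)\quad\text{a.e. in }\Omega.
\end{equation}
If $u$ is flat at a point of $\Omega$, or vanishes on a subset of $\Omega$ of positive measure, then $u=0$ a.e. in $\RR^n$.
\end{thm}

The gradient term is absent when $d=0$. By interior elliptic regularity, the hypothesis $u\in H^{2s}_{\loc}(\Omega)$ holds whenever $u\in H^s(\RR^n)$ and $\fl u\in L^2_{\loc}(\Omega)$.

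\begin{cor}[Uniqueness from one measurement]
\label{cor:Calderon}
Let $s\in(0,1)$ and $c_1,c_2\in L^\infty(\Omega)$. For $i=1,2$, let $u_i\in H^s(\RR^n)$ solve $\fl u_i+c_iu_i=0$ in $\Omega$, with $u_1\not\equiv0$. If $u_1=u_2$ and $\fl u_1=\fl u_2$ on a non-empty open subset of $\RR^n\setminus\bar\Omega$, then $c_1=c_2$ a.e. in $\Omega$.
\end{cor}

When $s<1/2$ the drift is the term of highest order in \eqref{eq:Equation}. Epstein and Pop \cite{Epstein_Pop} showed that, if the drift is smooth and does not vanish, solutions still gain $2s$ derivatives, as they would for an elliptic operator. Our second theorem shows that this resemblance does not extend to unique continuation.

\begin{thm}[Failure in the supercritical regime]
\label{thm:Negative}
Let $n\geq2$ and $s\in(0,1/2)$. Let $\nu$ be a real, smooth vector field near $0\in\RR^n$ with $\nu(0)\neq0$. Then there are a neighborhood $\Omega$ of $0$, real coefficients $b,c\in C^\infty(\Omega)$, and a real solution $u\in C^\infty_c(\RR^n)$ of \eqref{eq:Equation} such that
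\begin{enumerate}
\item $u$, $b-\nu$ and $c$ are flat at $0$;
\item $|u|+|\nabla u|>0$ on $\Omega\setminus\{0\}$.
\end{enumerate}
\end{thm}

\begin{rmk}[The critical case]
\label{rmk:Critical}
The function $u(x)=\exp(-(-ix_1)^{-1/2})$ is smooth and flat at $0$. It extends to a bounded holomorphic function of $x_1$ in the upper half plane, so $(-\Delta)^{1/2}u+i\partial_1u=0$. Thus, for $n\geq2$, inequality \eqref{eq:Inequality} with $d=1$ has the strong unique continuation property if and only if $s>1/2$. We do not settle the case $s=1/2$ with \emph{real} coefficients, nor continuation from sets of positive measure when $s\leq1/2$ and $b\neq0$.
\end{rmk}

Theorem \ref{thm:Negative} rests on the main idea of \cite{Epstein_Pop}. In coordinates given by the flow of $\nu$, the operator becomes $\partial_n+P$, with $P$ of order $2s$, and it behaves like a heat operator with time variable $y_n$. An oscillation at distance $r$ from the invariant hyperplane $\{y_1=0\}$ then stays almost unchanged for a time $r^\theta$, for any $\theta>2s$. Since we may take $\theta<1$, it can be cut off at a distance from the origin much larger than $r$, where a flat function is much larger too. The nonlocal part of $P$ lets us place a second function along the hyperplane, which absorbs the errors of these cut-offs.

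For Theorem \ref{thm:Positive} we straighten the dilation field $x\cdot\nabla$ instead. This makes $|x|^{2s}\fl$ a multiplier. Its symbol has a long row of poles, which is absent when $s=1$. The poles force the Mellin transform of a flat solution to be very small near the characteristic set, and away from that set the drift is of lower order.

\subsection{Comparison with previous research}
\label{subsec:Previous}
Fall and Felli \cite{Fall_Felli} prove unique continuation from points and from measurable sets for differentiable potentials, using a frequency function for the Caffarelli--Silvestre extension. Yu \cite{Yu} treats fractional powers of operators with variable coefficients. R\"uland \cite{Ruland} uses Carleman estimates for the extension and allows rough potentials when $s\geq1/4$. For $s<1/4$ her result requires differentiability. Ghosh, R\"uland, Salo and Uhlmann \cite{GRSU} prove continuation from measurable sets for $c\in L^\infty$ and $s\geq1/4$. They deduce Corollary \ref{cor:Calderon} in that range, and for continuous potentials in general. Garc\'ia-Ferrero and R\"uland \cite{GFR} allow lower order terms with as many derivatives as the integer part of $s$, which excludes a drift when $s<1$. The inverse problem with drift is studied for $s>1/2$ in \cite{CLR}, and recent gradient estimates for $s\geq 1/2$ are in \cite{Xue_Zhang}. We know of no earlier result like Theorem \ref{thm:Negative}, or like the case $d=1$ of Theorem \ref{thm:Positive}, although very recent preprints may have escaped us.

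Several of our tools are borrowed. Mellin multipliers given by quotients of Gamma functions were used for unique continuation by Jerison and Kenig \cite{Jerison_Kenig}. Seo \cite{Seo} applied their estimates to solutions of fractional equations that vanish on an open set. The case $d=0$ of our proof is close to their argument, and the use of the poles when $d=1$ is the new element. Lemma \ref{lem:Flat} combines the pointwise estimates of Calder\'on and Zygmund \cite{CZ} with the use of density points in \cite{FG}. Prescribing derivatives through the nonlocal term is an idea of Dipierro, Savin and Valdinoci \cite{DSV}. Gluing approximate solutions, and then defining the coefficients as quotients, is the method of Cohen and Pli\'s; see \cite[\S 13.6]{Hormander}, and \cite{Alinhac} for flat solutions of differential equations.

\subsection{Outline of the article}
\label{subsec:Outline}
In \S\ref{sec:Taylor} we prove two lemmas about the Taylor coefficients of \eqref{eq:Kernel}. Theorem \ref{thm:Positive} and Corollary \ref{cor:Calderon} are proved in \S\ref{sec:Positive}. In \S\ref{subsec:Flow} we straighten the drift, in \S\ref{subsec:Approximate} we build two families of approximate solutions, and in \S\ref{subsec:Gluing} we glue them to prove Theorem \ref{thm:Negative}.

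\subsection{Notations and conventions}
\label{subsec:Notation}
We write $\widehat u(\xi)=\int e^{-ix\cdot\xi}u(x)\,dx$, $D=-i\partial$, $\langle z\rangle=(1+|z|^2)^{1/2}$ and $B_r=B_r(0)$. Norms in $C^j$ are taken over $\RR^n$, and $C^\infty_b$ is the space of functions with all derivatives bounded. The class $S^m_{1,0}$ consists of the symbols with $|\partial_y^\alpha\partial_\xi^\beta p|\leq C_{\alpha,\beta}\langle\xi\rangle^{m-|\beta|}$, and $T_p$ is the operator with symbol $p$. We fix a smooth, non-increasing function $\chi$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and we let
$$
\psi(\sigma):=\chi(\sigma)-\chi(2\sigma).
$$
A function in $L^1_s(\RR)$, regarded as a function on $\RR^2$, belongs to $L^1_s(\RR^2)$ and has the same fractional Laplacian. We may therefore assume from now on that $n\geq2$.

\section{Taylor coefficients of the nonlocal term}
\label{sec:Taylor}

Let $K(y)=|y|^{-n-2s}$. The derivatives $\partial^\beta K$ are linearly independent on every non-empty open subset of $\RR^n\setminus\{0\}$. Indeed, if $Q(\partial)K$ vanishes on such a set for a polynomial $Q$, then by analyticity it vanishes on $\RR^n\setminus\{0\}$. By \eqref{eq:Kernel}, $Q(i\xi)|\xi|^{2s}$ is then the Fourier transform of a distribution supported at $0$, hence a polynomial. Since $|t|^{2s}$ is not a rational function on $\RR$, this forces $Q=0$.

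We include a proof of the theorem of Riesz in the class that we need.

\begin{lem}[Continuation from open sets]
\label{lem:Riesz}
If $u\in L^1_s$ and $u=\fl u=0$ in a ball, then $u=0$ a.e.
\end{lem}

\begin{proof}
Center the ball at $0$. If $Q$ is a homogeneous polynomial of degree $k$, then $Q(\partial)K=K(y)Q^*(y/|y|^2)$, where $Q^*$ is also homogeneous of degree $k$. The map $Q\mapsto Q^*$ is injective, hence bijective. Differentiating \eqref{eq:Kernel} at $0$, we find that the image of the finite measure $uK\,dy$ under $y\mapsto y/|y|^2$ annihilates all polynomials. This image has compact support, so it is zero.
\end{proof}

\begin{lem}[A nonlocal Borel lemma]
\label{lem:Borel}
Let $\mathcal G$ be a bounded set of real functions in $C^\infty_b$. For each $g\in\mathcal G$ there is a real function $v$, supported in $\bar B_1$, such that both $v$ and $g+\fl v$ are flat at $0$. The functions $v$ can be taken in a bounded subset of $C^\infty_b$.
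\end{lem}

\begin{proof}
By linear independence, for each $\beta$ there is a real function $v_\beta\in C^\infty_c(B_1\setminus\bar B_{1/2})$ such that
$$
\partial^\gamma\fl v_\beta(0)=\delta_{\beta\gamma},\quad\forall\,|\gamma|\leq|\beta|.
$$
The function $v_\beta^\varepsilon=\varepsilon^{|\beta|+2s}v_\beta(\cdot/\varepsilon)$ has the same property, and its $C^{|\beta|}$ norm is $O(\varepsilon^{2s})$. We define inductively, for $j\geq0$,
$$
v_j:=-\sum_{|\beta|=j}a_\beta v_\beta^{\varepsilon_j},\qquad a_\beta:=\partial^\beta\Big(g+\fl\sum_{i<j}v_i\Big)(0).
$$
Once $\varepsilon_0,\dots,\varepsilon_{j-1}$ are fixed, the numbers $a_\beta$ with $|\beta|=j$ are bounded on $\mathcal G$. So we can choose $\varepsilon_j\leq1$, independent of $g$, such that $\|v_j\|_{C^j}\leq2^{-j}$. The series $v=\sum v_j$ converges in $C^\infty_b$, with bounds independent of $g$, and each of its terms vanishes near $0$. Since $\fl:C^{j+2}\to C^j$ is bounded, all derivatives of $g+\fl v$ vanish at $0$.
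\end{proof}

\section{Unique continuation}
\label{sec:Positive}

In this section $u$ satisfies \eqref{eq:Inequality}, and we write
$$
f:=\fl u\in L^2_{\loc}(\Omega),\qquad \kappa:=\min\{1,2s-d\}>0.
$$
After a translation and a dilation, which changes only $C_0$, we assume that $B_{30}\subset\Omega$. We also assume that the origin is either a point where $u$ is flat or a density point of $\{u=0\}$. In both cases there is a measurable set $E$, of density one at $0$, such that $u\one_E$ is flat at $0$.

\subsection{The order of vanishing}

\begin{lem}[Flatness of the solution and of its fractional Laplacian]
\label{lem:Flat}
The functions $u$, $d\,\nabla u$ and $f$ are flat at $0$.
\end{lem}

\begin{proof}
Let $\|v\|_r^2:=r^{-n}\int_{B_r}|v|^2$. Suppose that $\|f\|_r=O(r^a)$, and that $\gamma:=a+2s$ is not an integer. The bound holds for all $a\leq-n/2$. Let $I$ be the Riesz potential of order $2s$, whose kernel is a multiple of $|x|^{2s-n}$. For $k\geq0$, let $r_k=2^{-k}$ and $f_k=f\one_{\{r_k/2<|x|\leq r_k\}}$. The function $h=u-I(f\one_{B_1})$ belongs to $L^1_s$ and satisfies $\fl h=0$ in $B_1$, so it is smooth there. We also have
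$$
|\partial^\beta If_k|\leq C_\beta r_k^{\gamma-|\beta|}\quad\text{on }B_{r_k/4}.
$$
Let $p_k$ and $p_{-1}$ consist of the terms of degree less than $\gamma$ in the Taylor series at $0$ of $If_k$ and of $h$, respectively. The series $p=\sum_{k\geq-1}p_k$ converges. For $r=r_j$ with $j\geq2$,
$$
u-p=(h-p_{-1})+\sum_{k=0}^{j-2}(If_k-p_k)+I(f\one_{B_{2r}})-\sum_{k\geq j-1}p_k.
$$
Let $i$ be the least non-negative integer greater than $\gamma$. On $B_r$, the first two terms are bounded by $C\sum_{k\leq j-2}r_k^{\gamma-i}r^i\leq Cr^\gamma$. The last is bounded by $C\sum_{k\geq j-1}\sum_{|\beta|<\gamma}r_k^{\gamma-|\beta|}r^{|\beta|}\leq Cr^\gamma$. In the same way, the gradients of these terms are bounded by $Cr^{\gamma-1}$. To the third term we apply Young's inequality, noting that the gradient of the kernel is locally integrable when $s>1/2$. We obtain
$$
\|u-p\|_r+d\,r\|\nabla(u-p)\|_r\leq Cr^\gamma.
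$$
It follows that $\|p\one_E\|_r=O(r^\gamma)$. If $p\neq0$, let $i'<\gamma$ be the lowest degree in $p$. Then $\|p\|_r\geq cr^{i'}$ and $\|p\one_{E^c}\|_r=o(r^{i'})$, which is a contradiction. Hence $p=0$, and \eqref{eq:Inequality} gives $\|f\|_r=O(r^{a+2s-d})$. We iterate, lowering $a$ slightly whenever $a+2s$ is an integer.
\end{proof}

\subsection{Change of coordinates}
\label{subsec:Mellin}
The field $x\cdot\nabla$ is the derivative with respect to $\log|x|$. The Fourier--Laplace transform in this variable is
$$
\widetilde v(z):=\int_0^\infty r^{-z}v(r\,\cdot)\,\frac{dr}{r}\in L^2(S^{n-1}).
$$
Let $\|\cdot\|$ be the norm of $L^2(S^{n-1})$, and let $\Pi_\ell$ be the projection onto the spherical harmonics of degree $\ell$. Plancherel's theorem gives
\begin{equation}
\label{eq:Plancherel}
[v]_\tau^2:=\int_{\RR^n}|x|^{-2\tau-n}|v|^2\,dx=\frac1{2\pi}\int_\RR\|\widetilde v(\tau+i\sigma)\|^2\,d\sigma.
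\end{equation}
We define
$$
\Lambda_\ell(z):=2^{2s}\,\frac{\Gamma\big(\frac{\ell-z}2+s\big)}{\Gamma\big(\frac{\ell-z}2\big)}\,\frac{\Gamma\big(\frac{\ell+n+z}2\big)}{\Gamma\big(\frac{\ell+n+z}2-s\big)}.
$$

\begin{lem}[The symbol of $|x|^{2s}\fl$]
\label{lem:Symbol}
There is a constant $c=c(n,s)>0$ such that the following hold for all $\ell\geq0$.
\begin{enumerate}
\item If $w\in H^{2s}(\RR^n)$ has compact support and $g=|x|^{2s}\fl w$, then $\Pi_\ell\widetilde g(z)=\Lambda_\ell(z)\Pi_\ell\widetilde w(z)$ for $-n<\re z<-n/2$.
\item If $\re z=j+s$ with $j\geq1$ an integer, then $|\Lambda_\ell(z)|\geq c\langle z-\ell\rangle^s|z+\ell|^s$.
\item For each integer $k\geq0$, $\Lambda_\ell$ has a simple pole at $\ell+2s+2k$, with residue of modulus at least $c$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $Y=Y(x/|x|)$ be a spherical harmonic of degree $\ell$. By \cite[Theorem IV.4.1]{Stein_Weiss}, for $0<\re a<n$ the Fourier transform of $|x|^{-a}Y$ is
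$$
i^{-\ell}\pi^{n/2}2^{n-a}\,\frac{\Gamma((\ell+n-a)/2)}{\Gamma((\ell+a)/2)}\,|\xi|^{a-n}Y.
$$
Taking $a=z+n-2s$ and $a=z+n$, we obtain
$$
\fl\big(|x|^{2s-z-n}Y\big)=\Lambda_\ell(z)|x|^{-z-n}Y,\qquad 2s-n<\re z<0.
$$
Pairing this identity with $w\in C^\infty_c$ gives (1) in this strip, and then in $-n<\re z<0$ by analytic continuation. For $w\in H^{2s}$ we mollify. We can pass to the limit when $-n<\re z<-n/2$, because $|x|^{-z-n}\in L^2_{\loc}$ and $|g|\leq C\|w\|_{L^1}|x|^{-n}$ for large $|x|$.

For (2), let $\zeta=(\ell-z)/2$. The real parts of $\zeta$ and $\zeta+s$ are at distance at least $\min\{s,1-s\}/2$ from $\ZZ$. Hence $|\Gamma(\zeta+s)/\Gamma(\zeta)|$ is comparable to $\langle\zeta\rangle^s$. This follows from Stirling's formula if $\re\zeta>0$, and otherwise from Stirling's formula and the identity
$$
\frac{\Gamma(\zeta+s)}{\Gamma(\zeta)}=\frac{\sin\pi\zeta}{\sin\pi(\zeta+s)}\,\frac{\Gamma(1-\zeta)}{\Gamma(1-\zeta-s)}.
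$$
The second quotient in $\Lambda_\ell$ is comparable in modulus to $|z+\ell|^s$. Finally, the residue in (3) has modulus
$$
2^{2s+1}\,\frac{\sin\pi s}{\pi}\,\frac{\Gamma(k+1+s)}{\Gamma(k+1)}\,\frac{\Gamma(\ell+k+n/2+s)}{\Gamma(\ell+k+n/2)}\geq c.\qedhere
$$
\end{proof}

\subsection{Weighted estimates}

\begin{proof}[Proof of Theorem \ref{thm:Positive}]
If $u$ vanishes near $0$, then so does $f$, and Lemma \ref{lem:Riesz} applies. We assume that $u$ does not vanish a.e. in any neighborhood of $0$, and we reach a contradiction in four steps.

\setcounter{step}{0}
\begin{step}[Localization]
Let $w=\chi(|x|/10)u\in H^{2s}(\RR^n)$. By \eqref{eq:Kernel}, we have $\fl w=f+h$ in $B_1$, where
$$
h(x)=c_{n,s}\int_{|y|\geq10}(u-w)(y)\,|x-y|^{-n-2s}\,dy.
$$
For $\vartheta\in S^{n-1}$, the function $t\mapsto h(t\vartheta)$ is holomorphic in the disc $|t|\leq2$, with a bound independent of $\vartheta$. Therefore $h(r\vartheta)=\sum_kh_k(\vartheta)r^k$, with $\|h_k\|\leq C2^{-k}$.

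Let $g=|x|^{2s}\fl w$, $g_0=|x|^{2s}f\one_{B_1}$ and $g_1=g\one_{B_1^c}$. By Lemma \ref{lem:Flat}, $\widetilde w$ and $\widetilde g_0$ are entire, and $\widetilde g_1$ is holomorphic in $\re z>-n$. Writing $w_\ell=\Pi_\ell\widetilde w$, we obtain from Lemma \ref{lem:Symbol}(1) and analytic continuation that
\begin{equation}
\label{eq:Mellin_identity}
\Lambda_\ell(z)w_\ell(z)=\Pi_\ell\Big(\widetilde g_0(z)+\widetilde g_1(z)+\sum_{k\geq0}\frac{h_k}{k+2s-z}\Big),\qquad\re z>-n.
\end{equation}
Comparing residues and using Lemma \ref{lem:Symbol}(3), we find that
\begin{equation}
\label{eq:Nodes}
\|w_\ell(\ell+2s+2k)\|\leq C,\quad\forall\,\ell,k\geq0.
\end{equation}
\end{step}

\begin{step}[The basic estimate]
The function
$$
G(\tau):=\big[\,|w|+d\,|x||\nabla w|\,\big]_\tau
$$
is finite by Lemma \ref{lem:Flat}, and it is log-convex by H\"older's inequality. Let $G_j=G(j+s)$ and $q_j=G_j/G_{j-1}$. The sequence $q_j$ is non-decreasing. Since $w$ does not vanish near $0$, we have $G_j^{1/j}\to\infty$, and so $q_j\to\infty$. Inequality \eqref{eq:Inequality} and log-convexity give
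$$
[g_0]_{j+s}\leq C_0G(j+s-\kappa)\leq C_0q_j^{-\kappa}G_j.
$$
The other two terms on the right of \eqref{eq:Mellin_identity} are bounded in $L^2$ on the lines $z=j+s+i\sigma$, uniformly in $j\geq1$. Let
$$
H_j^2:=\sum_\ell\int_\RR\langle z-\ell\rangle^{2s}|z+\ell|^{2s}\|w_\ell(z)\|^2\,d\sigma,\qquad z=j+s+i\sigma.
$$
By Lemma \ref{lem:Symbol}(2) and \eqref{eq:Plancherel},
\begin{equation}
\label{eq:Basic}
H_j\leq Cq_j^{-\kappa}G_j+C.
\end{equation}
In particular, $H_j=o(G_j)$. On the other hand, $r\partial_r$ acts as multiplication by $z$, and the spherical Laplacian has eigenvalues $\ell(\ell+n-2)$. Therefore
\begin{equation}
\label{eq:G_bound}
G_j^2\leq C\sum_\ell\int_\RR|z+\ell|^{2d}\|w_\ell(z)\|^2\,d\sigma.
\end{equation}
If $d=0$, this gives $G_j\leq CH_j$, which is a contradiction. From now on $d=1$ and $s>1/2$.
\end{step}

\begin{step}[Choice of a line]
On the line $\re z=j+s$ we have $|z+\ell|\leq\langle z-\ell\rangle+4j$. Since $1-s<s$, it follows that
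\begin{equation}
\label{eq:Ratio}
\frac{|z+\ell|}{\langle z-\ell\rangle^s|z+\ell|^s}\leq1+\frac{(4j)^{1-s}}{\langle z-\ell\rangle^s}.
\end{equation}
Thus $G_j\leq CjH_j$, and \eqref{eq:Basic} gives $q_j\leq(Cj)^{1/\kappa}$ for large $j$.

Let $J$ be a large integer and $m=\lceil J^{(1-s)/s}\rceil$. Then $m\log J=o(J)$, because $s>1/2$. The interval $[J,2J]$ contains at least $J/(80m)$ consecutive intervals of length $40m$, and $\log q_{2J}-\log q_J\leq C\log J$. So there is $j\in[J,2J]$ such that $q_{j+20m}\leq2^{1/20}q_{j-20m}$. For this $j$, log-convexity gives
$$
G(\tau)\leq2^mq_j^{\tau-j-s}G_j,\quad\forall\,|\tau-j-s|\leq20m.
$$
Let $\Psi(z):=q_j^{j+s-z}\widetilde w(z)$. By \eqref{eq:Plancherel} and the mean value inequality on discs of radius one,
\begin{equation}
\label{eq:Strip}
\|\Psi(z)\|\leq2^{m+1}G_j,\quad\forall\,|\re z-j-s|\leq20m-1.
\end{equation}
\end{step}

\begin{step}[Interpolation at the poles]
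Fix $\ell$ and $z$ with $\re z=j+s$ and $|z-\ell|\leq m$. Let $z_k=\ell+2s+2k$ for $0\leq k<m$. Let $\varpi(\zeta)=\prod_k(\zeta-z_k)$, and let $L_k$ be the Lagrange polynomials of these nodes. Hermite's formula reads
$$
\Pi_\ell\Psi(z)=\sum_kL_k(z)\,\Pi_\ell\Psi(z_k)+\frac1{2\pi i}\oint_{|\zeta-z_0|=18m}\frac{\varpi(z)}{\varpi(\zeta)}\,\frac{\Pi_\ell\Psi(\zeta)}{\zeta-z}\,d\zeta.
$$
The circle lies in the strip of \eqref{eq:Strip}. On it, $|\zeta-z_k|\geq16m$ and $|\zeta-z|\geq16m$, while $|z-z_k|\leq4m$. So the integral term has norm at most $3\cdot2^{-m}G_j$. Next,
$$
\sum_k|L_k(z)|\leq\sum_k\frac{(4m)^{m-1}}{2^{m-1}k!\,(m-1-k)!}=\frac{(4m)^{m-1}}{(m-1)!}\leq e^{4m},
$$
and $\|\Pi_\ell\Psi(z_k)\|\leq Cq_j^{m+2}$ by \eqref{eq:Nodes}. The sum over the nodes therefore has norm at most $e^{Cm\log J}=e^{o(J)}$. This is less than $2^{-m}G_j$ for large $J$, since $G_j\geq e^j$. We conclude that
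$$
\|w_\ell(z)\|\leq2^{2-m}G_j,\quad\text{if }\re z=j+s\text{ and }|z-\ell|\leq m.
$$
The part of the right-hand side of \eqref{eq:G_bound} where $|z-\ell|\leq m$ is thus at most $Cm^2j^24^{-m}G_j^2=o(G_j^2)$. Where $|z-\ell|>m$, the right-hand side of \eqref{eq:Ratio} is bounded, by the choice of $m$. So this part is at most $CH_j^2=o(G_j^2)$. Hence $G_j=o(G_j)$ along the chosen indices, which is a contradiction.
\end{step}
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Calderon}]
Lemma \ref{lem:Riesz} gives $u_1=u_2$, so $(c_1-c_2)u_1=0$ in $\Omega$. By Theorem \ref{thm:Positive}, $u_1\neq0$ a.e. in $\Omega$.
\end{proof}

\section{Flat solutions in the supercritical regime}
\label{sec:Negative}

In this section $n\geq2$ and $s\in(0,1/2)$. We write $y=(y_1,\bar y)$, with $\bar y=(y_2,\dots,y_n)$, and a bar on a derivative refers to the variables $\bar y$. We fix exponents $\theta$, $\lambda$, $\lambda'$ and $\eta>0$ such that
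\begin{equation}
\label{eq:Exponents}
1+2\eta<\lambda<\lambda'<1/\theta<2,\qquad \theta-2s(1+2\eta)\geq\eta.
\end{equation}
This is possible precisely because $s<1/2$.

\subsection{Change of coordinates}
\label{subsec:Flow}
We follow \cite[\S 3]{Epstein_Pop}. After a rotation, $\nu(0)=\nu_0e_n$ with $\nu_0>0$. Let $\Phi_0(y)$ be the point reached at time $y_n$ by the flow of $\nu/\nu_0$ started from $(y_1,\dots,y_{n-1},0)$. Then $\Phi_0(y)=y+O(|y|^2)$. For small $\varepsilon$, the map
$$
\Phi(y):=y+\chi(|y|/\varepsilon)\big(\Phi_0(y)-y\big)
$$
is a diffeomorphism of $\RR^n$. It is the identity outside a ball, and its Jacobian matrix satisfies $\|J\Phi-I\|\leq1/2$. With $\Phi^*u=u\circ\Phi$, we have near $0$ that
\begin{equation}
\label{eq:Straightened}
\nu_0^{-1}\Phi^*\big(\fl+\nu\cdot\nabla\big)(\Phi^{-1})^*=\partial_n+P=:\cL,
\end{equation}
where $P:=\nu_0^{-1}\Phi^*\fl(\Phi^{-1})^*$ maps real functions to real functions.

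We use the following form of the invariance of pseudo-differential operators, which is a case of \cite[Lemma 3.1]{Epstein_Pop}; see also \cite[Theorem 18.1.17]{Hormander}. If $\Phi$ is as above and $a(\xi)\in S^m_{1,0}$, then $\Phi^*T_a(\Phi^{-1})^*=T_p$, where $p\in S^m_{1,0}$ and $p-a(J\Phi(y)^{-T}\xi)\in S^{m-1}_{1,0}$. We apply this to $a=\nu_0^{-1}(1-\chi(|\xi|))|\xi|^{2s}$, and obtain
$$
P=T_p+\cE,\qquad p\in S^{2s}_{1,0},
$$
where the kernel of $\cE$ is in $C^\infty_b(\RR^{2n})$. Moreover, with $p_0(y):=\nu_0^{-1}|J\Phi(y)^{-T}e_1|^{2s}$, which is smooth and bounded below,
\begin{equation}
\label{eq:Principal}
\big|\partial_y^\gamma\big(p(y,\xi_1,0)-p_0(y)|\xi_1|^{2s}\big)\big|\leq C_\gamma|\xi_1|^{2s-1},\quad\forall\,\xi_1\neq0.
\end{equation}

\subsection{Construction of approximate solutions}
\label{subsec:Approximate}
The parameter $r$ runs over the sufficiently small powers of $1/2$, and
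$$
\rho:=r^{1+\eta},\qquad\varphi(y_1):=|y_1|^{-2\eta}.
$$
A family of smooth functions $v_r$ is \emph{moderate} if for each $j$ there is $M_j$ such that $\|v_r\|_{C^j}=O(r^{-M_j})$. It is \emph{negligible} if $\|v_r\|_{C^j}=O(r^M)$ for all $j$ and $M$.

The next two proofs share a diagonal argument. For each integer $L\geq1$ we build families for which the remainder is $O(r^{\eta L-M_j})$ in $C^j$, for $j\leq L$. All exponents $M_j$, including those in the moderate bounds, are independent of $L$, although the constants are not. We then take $L=L(r)\to\infty$ so slowly that the finitely many constants with $j\leq L$ are at most $\log(1/r)$. The resulting families are moderate and the remainder is negligible.

\begin{lem}[Oscillations carried by the drift]
\label{lem:U}
There are moderate families of real functions, $U_r$ and $E_r$, such that $\cL U_r-E_r$ is negligible and the following hold.
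\begin{enumerate}
\item $U_r$ is supported in $\{r/2\leq|y_1|\leq2r,\ |y|\leq2r^\theta\}$, and $E_r$ is supported in $\{|y|\geq r^\theta\}$.
\item For $|y|<r^\theta$ we have $U_r=\re(e^{i\varphi}a_r)$, where
$$
|a_r-\psi(|y_1|/r)|\leq r^{\eta-o(1)},\quad|\partial_1a_r|\leq r^{-1-\eta-o(1)},\quad|\bar\nabla a_r|\leq r^{-\theta-o(1)}.
$$
\end{enumerate}
\end{lem}

\begin{proof}
Let $\cA$ be the class of families of functions on $\{|y|\leq2r^\theta\}$ with
$$
|\partial_1^j\bar\partial^\alpha a|\leq C_{j,\alpha}\rho^{-j}r^{-\theta|\alpha|}.
$$
We use a partition of unity in $y_1$ on the scale $\rho$ to write
$$
\psi(|y_1|/r)e^{i\varphi(y_1)}=\sum_me^{i\xi_my_1}a^0_m(y_1).
$$
There are $O(r^{-\eta})$ terms, with bounded overlap, and $\xi_m$ is the value of $\varphi'$ at a point in the support of the $m$-th term. Thus $|\xi_m|$ is comparable to $r^{-1-2\eta}$. Since $\rho^2|\varphi''|\leq C$, the functions $a_m^0$ belong to $\cA$. This and all later bounds are uniform in $m$.

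Define the differential operator
$$
Q_m:=\sum_{|\alpha|<L}\frac1{\alpha!}\,\partial_\xi^\alpha p(y,\xi_me_1)D^\alpha.
$$
It maps $\cA$ to $|\xi_m|^{2s}\cA$. If $a\in\cA$ has compact support, then
\begin{equation}
\label{eq:WKB}
\big\|P(e^{i\xi_my_1}a)-e^{i\xi_my_1}Q_ma\big\|_{C^j}=O(r^{\eta L-M_j}).
\end{equation}
To see this, write
$$
T_p(e^{i\xi_my_1}a)=(2\pi)^{-n}e^{i\xi_my_1}\int e^{iy\cdot\zeta}p(y,\xi_me_1+\zeta)\,\widehat a(\zeta)\,d\zeta.
$$
The Taylor remainder of order $L$ of $p$ at $\zeta=0$, and each of its $y$-derivatives, is bounded by $C|\xi_m|^{2s-L}|\zeta|^L$. This follows from Taylor's formula if $|\zeta|\leq|\xi_m|/2$, and by bounding each term separately otherwise. Now use that $|\widehat a(\zeta)|\leq C_M\langle\rho\zeta\rangle^{-M}$ for all $M$, and that $\rho|\xi_m|\geq cr^{-\eta}$. The contribution of $\cE$ is $O(r^{\eta L})$, by $L$ integrations by parts in $y_1$. This proves \eqref{eq:WKB}.

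We now solve $(\partial_n+Q_m)a=0$ as an evolution equation in $y_n$. The operator $Va:=\int_0^{y_n}a(y_1,\dots,y_{n-1},t)\,dt$ maps $\cA$ to $r^\theta\cA$. By \eqref{eq:Exponents}, $VQ_m$ maps $\cA$ to $r^\eta\cA$, and it does not enlarge the support in $y_1$. Let
$$
a_m:=\sum_{k=0}^L(-VQ_m)^ka_m^0.
$$
Then $a_m-a_m^0\in r^\eta\cA$. Since $\partial_na_m^0=0$, the sum telescopes to give
$$
(\partial_n+Q_m)a_m=Q_m(-VQ_m)^La_m^0\in r^{\eta L-1}\cA.
$$
With $\chi_r=\chi(|y|/r^\theta)$, we set
$$
U_r:=\re\sum_me^{i\xi_my_1}\chi_ra_m,\qquad E_r:=\re\sum_me^{i\xi_my_1}[\partial_n+Q_m,\chi_r]a_m.
$$
By \eqref{eq:WKB}, $\cL U_r-E_r$ is $O(r^{\eta L-M_j})$ in $C^j$, with larger exponents $M_j$. Property (1) is clear. Property (2) holds with $a_r=\sum_me^{i(\xi_my_1-\varphi)}a_m$, because $a_r-\psi(|y_1|/r)\in r^\eta\cA$.
\end{proof}

The second family has a prescribed value near the hyperplane $\{y_1=0\}$. It is made to solve the equation there by means of sources placed at distance $\rho$.

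\begin{lem}[Approximate solutions along the invariant hyperplane]
\label{lem:W}
There are moderate families of real functions, $W_r$ and $F_r$, such that $\cL W_r-F_r$ is negligible and the following hold.
\begin{enumerate}
\item $W_r$ is supported in $\{r/2\leq|\bar y|\leq2r,\ |y_1|\leq2\rho\}$, and $F_r$ is supported in $\{|\bar y|\geq r/2,\ |y_1|\geq r^{1+2\eta}\}$.
\item $W_r=|\bar y|\,\psi(|\bar y|/r)$ for $|y_1|\leq\rho$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\cK$ be the class of families $\phi(\bar y)$, supported in $\{r/2\leq|\bar y|\leq2r\}$, with $|\bar\partial^\alpha\phi|\leq C_\alpha r^{-|\alpha|}$. Let $P_L$ be the operator whose symbol is the Taylor polynomial of $p$ in $\bar\xi$, at $\bar\xi=0$, of degree $L-1$. Consider
$$
v=\phi(\bar y)h(y_1/\rho),\qquad\phi\in\cK,\quad h\in C^\infty_c(-2,2),
$$
where the moments of $h$ of orders $0,\dots,L$ vanish. Then
$$
P_Lv=\sum_{|\alpha|<L}\frac{\bar D^\alpha\phi(\bar y)}{2\pi\,\alpha!}\int e^{i\zeta y_1/\rho}\,\partial^\alpha_{\bar\xi}p(y,\zeta/\rho,0)\,\widehat h(\zeta)\,d\zeta,
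$$
which is supported in $\{r/2\leq|\bar y|\leq2r\}$. For $|\alpha|\geq1$ we have $|\partial_y^\gamma\partial_{\bar\xi}^\alpha p|\leq C|\xi_1|^{2s-|\alpha|}$. We also have $\widehat h(\zeta)=O(|\zeta|^{L+1})$ and $\rho/r=r^\eta$. Taylor's formula therefore gives
\begin{equation}
\label{eq:P_L}
\|Pv-P_Lv\|_{C^j}=O(r^{\eta L-M_j}).
\end{equation}
Here the contribution of $\cE$ is $O(\rho^L)$, by the vanishing of the moments. The same bounds, together with \eqref{eq:Principal}, give
\begin{equation}
\label{eq:Leading}
\Big|\partial_1^j\bar\partial^\alpha\Big(\rho^{2s}P_Lv-p_0(y)\phi(\bar y)\,(|D|^{2s}h)(y_1/\rho)\Big)\Big|\leq Cr^\eta\rho^{-j}r^{-|\alpha|}.
\end{equation}

For $h\in C^\infty_c(1,2)$, formula \eqref{eq:Kernel} shows that $(|D|^{2s}h)^{(j)}(0)$ is a non-zero multiple of $\int h(t)t^{-1-2s-j}\,dt$. Distinct powers of $t$ are linearly independent. So there are $h_0,\dots,h_L\in C^\infty_c(1,2)$, with vanishing moments of orders $0,\dots,L$, such that
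$$
(|D|^{2s}h_i)^{(j)}(0)=\delta_{ij},\quad\forall\,0\leq i,j\leq L.
$$
We also choose $h_*\in C^\infty_c(-2,2)$, equal to $1$ on $[-1,1]$, with the same vanishing moments.

Let $\cL_L=\partial_n+P_L$. For a function $g$, and for $\boldsymbol\phi=(\phi_0,\dots,\phi_L)\in\cK^{L+1}$, let
$$
Zg:=\big(\rho^j\partial_1^jg(0,\cdot)\big)_{0\leq j\leq L},\qquad S\boldsymbol\phi:=\frac{\rho^{2s}}{p_0(0,\bar y)}\sum_{i=0}^L\phi_i(\bar y)h_i(y_1/\rho).
$$
The function $S\boldsymbol\phi$ vanishes for $|y_1|\leq\rho$. Hence \eqref{eq:Leading} gives $Z\cL_LS=I+\cR$, where $\cR$ maps $\cK^{L+1}$ to $r^\eta\cK^{L+1}$. We let
$$
W^0:=|\bar y|\,\psi(|\bar y|/r)\,h_*(y_1/\rho),\qquad\boldsymbol\phi^0:=Z\cL_LW^0.
$$
Since $r\rho^{-2s}\leq1$, we have $\boldsymbol\phi^0\in\cK^{L+1}$. Now define
$$
W:=W^0-S\sum_{k<L}(-\cR)^k\boldsymbol\phi^0,\qquad g:=\cL_LW.
$$
Then $Zg=(-\cR)^L\boldsymbol\phi^0\in r^{\eta L}\cK^{L+1}$, and $|\partial_1^j\bar\partial^\alpha g|\leq Cr^{-1}\rho^{-j}r^{-|\alpha|}$ everywhere. Taylor's formula in $y_1$ shows that, for $j\leq L$,
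$$
|\partial_1^j\bar\partial^\alpha g|\leq Cr^{\eta(L-j)-1}\rho^{-j}r^{-|\alpha|}\quad\text{if }|y_1|\leq2r^\eta\rho=2r^{1+2\eta}.
$$
So $\chi(|y_1|/r^{1+2\eta})\,g$ is $O(r^{\eta L-M_j})$ in $C^j$. In view of \eqref{eq:P_L}, we may take $W_r=\re W$ and $F_r=(1-\chi(|y_1|/r^{1+2\eta}))\re g$.
\end{proof}

\subsection{Gluing}
\label{subsec:Gluing}

\begin{proof}[Proof of Theorem \ref{thm:Negative}]
We add up the two families with amplitudes that decay only slightly faster than every power of $r$. We then show that $\cL u$ is much smaller than $|u|+|\nabla u|$. Throughout, $R=|y|$ is small, and $o(1)$ refers to $R\to0$ with the order of differentiation fixed.

\setcounter{step}{0}
\begin{step}[Choice of the amplitudes]
For any function $\omega$ with values in $[0,1]$, let
$$
g:=\sum_r\Big(\omega(r)(\cL U_r-E_r)+\omega(r)^\lambda(\cL W_r-F_r)\Big).
$$
The families in this sum are negligible, so $g$ lies in a bounded subset of $C^\infty_b$ that does not depend on $\omega$. We apply Lemma \ref{lem:Borel} to $\nu_0(\Phi^{-1})^*g$ and pull back by $\Phi$. This gives a real $v\in C^\infty_c$ such that $v$ and $e:=g+\cL v$ are flat at $0$ and lie in a fixed bounded subset of $C^\infty_b$. Hence there are constants $A_j$, independent of $\omega$, such that
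\begin{equation}
\label{eq:Uniform_flat}
|\partial^\alpha v|+|\partial^\alpha e|\leq A_jR^j,\quad\forall\,|\alpha|\leq j.
\end{equation}

Only now do we choose $\omega$. Let $j(R)$ be the largest $j\leq1/R$ with $A_j\leq1/R$, so that $j(R)\to\infty$. We take $\omega(0)=0$ and $\omega(r)=r^{N(r)}$, where $N\geq1$ is an unbounded, non-decreasing, $1$-Lipschitz function of $\log\log(1/r)$ with $2N(r)\leq j(r)-1$ for small $r$. Then $\omega$ is increasing and, for each $a>0$, as $r\to0$,
\begin{equation}
\label{eq:Omega}
r=\omega(r)^{o(1)},\qquad\omega(r^a)=\omega(r)^{a+o(1)},\qquad\omega(2r)\leq C\log(1/r)\,\omega(r).
\end{equation}
The first relation implies that $\sum_{r\leq r_0}\omega(r)^ar^{-M}\leq\omega(r_0)^{a-o(1)}$ as $r_0\to0$, for every $M$. By \eqref{eq:Uniform_flat}, for each $\alpha$ and all small $R$,
\begin{equation}
\label{eq:v_e}
|\partial^\alpha v|+|\partial^\alpha e|\leq\omega(R)^2.
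\end{equation}
We define
$$
U:=\sum_r\omega(r)U_r,\qquad W:=\sum_r\omega(r)^\lambda W_r,\qquad u:=U+W+v.
$$
Both series converge in $C^\infty_c$, and each term vanishes near $0$. So $u$ is flat at $0$, and
\begin{equation}
\label{eq:Lu}
\cL u=\sum_r\omega(r)E_r+\sum_r\omega(r)^\lambda F_r+e.
\end{equation}
\end{step}

\begin{step}[Upper bounds]
We measure all quantities against
$$
\mu(y):=\omega(|y_1|)+\omega(R)^\lambda.
$$
On the support of $U_r$, the scale $r$ is comparable to $|y_1|$ and $r\geq(R/2)^{1/\theta}$. On the support of $W_r$, it is comparable to $R$. So \eqref{eq:Omega} gives
\begin{equation}
\label{eq:Upper_UW}
|\partial^\alpha U|\leq\omega(|y_1|)\,\omega(R)^{-o(1)},\qquad|\partial^\alpha W|\leq\omega(R)^{\lambda-o(1)}.
\end{equation}
With \eqref{eq:v_e}, it follows that
\begin{equation}
\label{eq:Upper_u}
|\partial^\alpha u|\leq\mu\,\omega(R)^{-o(1)}.
\end{equation}

At the point $y$, only the scales $r\leq R^{1/\theta}$ contribute to the first sum in \eqref{eq:Lu}. Each derivative of this sum is therefore bounded by $\omega(R)^{1/\theta-o(1)}$. Only scales with $r\leq2R$ and $r^{1+2\eta}\leq|y_1|$ contribute to the second sum. If $r_0$ is the largest of them, each derivative of that sum is bounded by
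$$
\omega(r_0)^{\lambda-o(1)}\leq\omega(r_0^{1+2\eta})\,\omega(r_0)^{\lambda-1-2\eta-o(1)}\leq\omega(|y_1|)\,\omega(R)^{\lambda-1-2\eta-o(1)}.
$$
By \eqref{eq:Exponents} and \eqref{eq:v_e}, there is $\delta>0$ such that, for each $\alpha$ and all small $R$,
\begin{equation}
\label{eq:Upper_Lu}
|\partial^\alpha\cL u|\leq\mu\,\omega(R)^\delta.
\end{equation}
\end{step}

\begin{step}[Lower bound]
We claim that
\begin{equation}
\label{eq:Lower}
|u|+|\nabla u|\geq\mu\,\omega(R)^{o(1)},\qquad y\neq0.
\end{equation}
By \eqref{eq:v_e}, and because $\lambda<2$, it is enough to prove this for $U+W$.

Suppose first that $|y_1|\geq R^{\lambda'}$. Since $\lambda'\theta<1$, we have $R<r^\theta$ for every $r$ comparable to $|y_1|$, so Lemma \ref{lem:U}(2) applies to all terms of $U$ that are present near $y$. Let
$$
\Theta:=\sum_r\omega(r)\psi(|y_1|/r)=\omega(|y_1|)\,\omega(R)^{o(1)}.
$$
By \eqref{eq:Omega}, the amplitudes $\omega(r)$ of these terms are at most $\Theta|y_1|^{-o(1)}$. It follows that
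$$
U=\Theta\big(\cos\varphi+o(1)\big),\qquad\partial_1U=-\Theta\varphi'\big(\sin\varphi+o(1)\big),\qquad|\bar\nabla U|\leq\Theta R^{-\lambda'\theta-o(1)}.
$$
Since $|\varphi'|\geq1$, we obtain
\begin{equation}
\label{eq:Lower_U}
|U|+|\partial_1U|\geq\Theta/2,\qquad|\bar\nabla U|=o(\Theta/R),\qquad\text{if }|y_1|\geq R^{\lambda'}.
\end{equation}

Suppose next that $|y_1|\leq R^{1+2\eta}$. Then $|y_1|<\rho$ for all terms of $W$ that are present near $y$. By Lemma \ref{lem:W}(2), $W=|\bar y|\sum_r\omega(r)^\lambda\psi(|\bar y|/r)$ near $y$. For $r\leq|\bar y|\leq2r$, the last sum equals
$$
\omega(r)^\lambda\chi(|\bar y|/r)+\omega(2r)^\lambda\big(1-\chi(|\bar y|/r)\big),
$$
so it is non-decreasing in $|\bar y|$. Hence
\begin{equation}
\label{eq:Lower_W}
W=\omega(R)^{\lambda+o(1)},\qquad\partial_1W=0,\qquad|\bar\nabla W|\geq W/R,\qquad\text{if }|y_1|\leq R^{1+2\eta}.
\end{equation}

There are now three cases.
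\begin{enumerate}
\item If $|y_1|\geq R^{1+2\eta}$, then $\omega(|y_1|)\geq\omega(R)^{1+2\eta+o(1)}$. So $W$ and $\nabla W$ are $o(\Theta)$ by \eqref{eq:Upper_UW}, and the claim follows from \eqref{eq:Lower_U}.
\item If $|y_1|\leq R^{\lambda'}$, then $\omega(|y_1|)\leq\omega(R)^{\lambda'-o(1)}$. So $U=o(W)$ by \eqref{eq:Upper_UW}, and the claim follows from \eqref{eq:Lower_W}.
\item Otherwise both \eqref{eq:Lower_U} and \eqref{eq:Lower_W} hold. If $\Theta\geq4W$, then
$$
|U+W|+|\partial_1(U+W)|\geq\Theta/2-W\geq\Theta/4.
$$
If $\Theta\leq4W$, then $|\bar\nabla(U+W)|\geq W/R-o(\Theta/R)\geq W/2$. Either way the lower bound is at least $\max\{\Theta,W\}/8$, which gives the claim.
\end{enumerate}
\end{step}

\begin{step}[Definition of the coefficients]
In a punctured neighborhood of $0$, let
$$
b_1:=-\frac{(\cL u)\,\nabla u}{u^2+|\nabla u|^2},\qquad c_1:=-\frac{(\cL u)\,u}{u^2+|\nabla u|^2}.
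$$
These are real and smooth, and $\cL u+b_1\cdot\nabla u+c_1u=0$. Each derivative of $b_1$ or $c_1$ is a finite sum of terms of the following form: a derivative of $\cL u$, times $2k+1$ derivatives of $u$, divided by $(u^2+|\nabla u|^2)^{k+1}$. By \eqref{eq:Upper_u}, \eqref{eq:Upper_Lu} and \eqref{eq:Lower}, such a term is bounded by $\omega(R)^{\delta-o(1)}$. Therefore $b_1$ and $c_1$ extend smoothly to the origin, and they are flat there. By \eqref{eq:Straightened}, the function $u\circ\Phi^{-1}$ solves \eqref{eq:Equation} near $0$ with
$$
b=\nu+\nu_0\,(J\Phi\,b_1)\circ\Phi^{-1},\qquad c=\nu_0\,c_1\circ\Phi^{-1}.
$$
It is flat at $0$, and property (2) of the theorem follows from \eqref{eq:Lower}.
\end{step}
\end{proof}

\end{document}
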